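\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\MSL}{{\mathbb{S}l}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
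\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Isogenies and the cohomology of the stabilizer group]
{Supersingular isogenies and the cohomology of the Morava stabilizer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a supersingular elliptic curve in characteristic $p\ge5$, and let
$S$ be a set of primes, none congruent to $0$ or $\pm1$ modulo $p$, which
contains a topological generator of $\ZZ_p^\times$. The degree $1$
quasi-isogenies of $C$ with denominators in $S$ form a dense subgroup of the
norm $1$ Morava stabilizer group. We compute its completed mod $p$ cohomology
groups in all degrees below $|S|$: they are those of $\Omega S^3$. For
infinite $S$ we deduce that the $K(2)$-local sphere is the fiber of a map
$Q_S\to\Sigma^{-2}Q_S$, where $Q_S$ is the homotopy fixed point spectrum of
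Morava $E$-theory for a discrete group of quasi-isogenies.
\end{abstract}

\maketitle

\section*{Introduction}

Let $p\ge5$ be a prime and let $C$ be a supersingular elliptic curve over
$\FF_p$. Its geometric endomorphisms are all defined over $\FF_{p^2}$. They
form a maximal order $\cO$ in the rational quaternion algebra $D$ of
discriminant $p$, and the degree is the reduced norm $N$. Passing to the
formal group $\widehat C$ identifies $(\cO\otimes\ZZ_p)^\times$ with the
Morava stabilizer group $\MS_2$. Write $\MSL_2$ for the subgroup of elements
of norm $1$, and put $\Gal=\Gal(\FF_{p^2}/\FF_p)$. The group
$\GG_2=\MS_2\rtimes\Gal$ acts on the Morava $E$-theory spectrum $E$ of
$\widehat C$ over $\FF_{p^2}$, and the continuous homotopy fixed point
spectrum is the $K(2)$-local sphere $\sph_{K(2)}$ \cite{DH}. Behrens and
Lawson \cite{BL} proved that isogenies generate a dense subgroup of $\MS_2$.
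Our aim is to find out how much of the cohomology of $\MS_2$, and how much of
the sphere, can be recovered from isogenies.

We fix a prime $\ell$ which topologically generates $\ZZ_p^\times$, and a
finite or infinite set of primes $S$ such that
\begin{equation}\label{eq:hyp}
\ell\in S,\qquad q\not\equiv0,\pm1\pmod p\quad\text{for all }q\in S.
\end{equation}
The prime $\ell$ itself always satisfies the second condition. Define
$$
\Gamma=\{x\in\cO[1/S]:N(x)\in\ell^\ZZ\},\qquad
\Gamma^1=\{x\in\cO[1/S]:N(x)=1\}.
$$
By \cite{BL} these groups are dense in $\MS_2$ and $\MSL_2$. We give them the
discrete topology and put
$$ Q_S=E^{h(\Gamma\rtimes\Gal)}. $$

\begin{thm}\label{thm:sphere}
If $S$ is infinite, the unit of $Q_S$ extends to a fiber sequence
$$ \sph_{K(2)}\longrightarrow Q_S\longrightarrow\Sigma^{-2}Q_S. $$
\end{thm}

For a profinite set $Y$, let $\Fun(Y)$ be the space of locally constant
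functions $Y\to\FF_p$. The groups
$$
H^i(\Gamma^1;\Fun(\MSL_2))=\varinjlim_V H^i(\Gamma^1\cap V;\FF_p),
$$
where $V$ runs over the open subgroups of $\MSL_2$, form the completed
cohomology of $\Gamma^1$. Density says that the group in degree $0$ is
$\FF_p$, and the higher groups measure the difference between the cohomology
of $\Gamma^1$ and that of $\MSL_2$. We derive Theorem~\ref{thm:sphere} from
the following computation.

\begin{thm}\label{thm:main}
Let $0\le i<|S|$.
\begin{enumerate}
\item The $\MSL_2$-module $H^i(\Gamma^1;\Fun(\MSL_2))$ is the trivial module
$\FF_p$ if $i$ is even, and is zero if $i$ is odd.
\item If $i>0$, then $H^i(\Gamma^1;\FF_p)=0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:wang}
Let $M$ be a finite-dimensional continuous $\FF_p$-representation of $\MSL_2$.
If $S$ is infinite, there is a long exact sequence, natural in $M$,
$$
\cdots\to H^i_c(\MSL_2;M)\to H^i(\Gamma^1;M)\to H^{i-2}(\Gamma^1;M)
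\to H^{i+1}_c(\MSL_2;M)\to\cdots.
$$
For any $S$ and $i<|S|$, the group $H^i(\Gamma^1;M)$ is unchanged when $S$ is
enlarged subject to \eqref{eq:hyp}.
\end{cor}

Two primes already give a finite description of the sphere. Suppose that
$S=\{\ell,q\}$ with $q\ne\ell$. Let $\cO^\sharp$ be a maximal order in the
quaternion algebra $D^\sharp$ of discriminant $p\ell q$, and put
$$
Y^\sharp=(D^\sharp)^\times\backslash(D^\sharp\otimes\Af)^\times/
\Af^\times\,(D^\sharp_\ell)^\times\prod_{r\ne p}(\cO^\sharp_r)^\times .
$$
The group $\GG_2$ acts on $Y^\sharp$ through
$\GG_2/\ZZ_p^\times\cong D_p^\times/\QQ_p^\times$ with finitely many orbits.
Their stabilizers $F_1,\dots,F_h$ contain $\ZZ_p^\times$ with finite index.

\begin{cor}\label{cor:two}
For $S=\{\ell,q\}$ there is a fiber sequence
$$
\sph_{K(2)}\longrightarrow Q_S\longrightarrow
\Sigma^{-2}\prod_{j=1}^hE^{hF_j}.
$$
\end{cor}

The range in Theorem~\ref{thm:main}(1) is sharp, and some congruence condition
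on $S$ is necessary (Remark~\ref{rem:sharp}). We do not treat sets containing
primes $q\equiv\pm1$, nor the cases $p=2$ and $p=3$.

The question comes from height $1$, where the $K(1)$-local sphere is the
homotopy fixed point spectrum of $p$-adic $K$-theory for the discrete group
$\ell^\ZZ$. At height $2$, the spectrum $Q_{\{\ell\}}$ is the
$K(2)$-localization of Behrens' spectrum $Q(\ell)$, which is built from
topological modular forms \cite{Btree}. Behrens conjectured that $Q(\ell)$
accounts for half of the sphere, the other half being its dual. He proved this
for $p=3$ and $\ell=2$ \cite{Bmod}, reinterpreting the resolution of
\cite{GHMR}. Versions with several primes were introduced in \cite{Bbeta}.
(There all $S$-units are allowed as degrees. Like \cite{BL}, we keep the
degrees in a cyclic group.) One might hope that enough isogenies would give the
sphere itself. Theorem~\ref{thm:main} shows that, under \eqref{eq:hyp}, there
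is exactly one obstruction. The fundamental class in $H^3_c(\MSL_2;\FF_p)$
dies on $\Gamma^1$, and this forces classes in degrees $2,4,\dots$, as in the
path fibration over $S^3$. The product in Corollary~\ref{cor:two} also has a
modular meaning. It is indexed by the supersingular points of the Shimura
curve of discriminant $\ell q$, up to Frobenius and the Atkin--Lehner
involution at $\ell$; compare \cite{HL}.

Theorem~\ref{thm:main} is also a congruence subgroup property in higher
degrees. For finite $S$ the group $\Gamma^1$ is a cocompact lattice of rank
$|S|$ in $\prod_{q\in S}SL_2(\QQ_q)$. With rational coefficients, part (2) is
the vanishing theorem of Garland and Casselman \cite{Garland,Casselman}. The
case $i=1$ is predicted by Serre's congruence subgroup conjecture, and follows
from \cite{PR,Rapinchuk} when $S$ has positive density. We know of no published
computation of the completed cohomology of these groups for $2\le i<|S|$. The
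closest precedent is for $SL_n(\ZZ)$ with $n$ large compared to the degree.
There Calegari and Emerton \cite{CE} proved finiteness, and Calegari
\cite{Calegari} computed the answer using algebraic $K$-theory and found a
class in degree $2$. The relation between $S$-arithmetic homology and level
raising is studied by Calegari and Venkatesh \cite{CV}.

Our main step is to show that the $q$-new quotient and the $q$-new subspace of
a space of quaternionic forms are isomorphic, compatibly with the Hecke
operators at all other primes. As in Ribet's work on level lowering
\cite{Ribet}, they are the two Frobenius eigenspaces in the cohomology of a
Shimura curve, so the Galois group provides maps between them. The difficulty
lies at the Eisenstein maximal ideals, where the problem is related to that of
finding the multiplicative subgroups of a Jacobian \cite{Mazur,Vatsal}. There
we use the $p$-adic Langlands correspondence and a theorem of Ludwig, in a way
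suggested by \cite{PasLudwig}, to show that one of these maps has finite kernel
and cokernel. Poincar\'e duality for $\MSL_2$ then forces it to be an
isomorphism.

Section~\ref{sec:trees} expresses the cohomology of $\Gamma^1$ in terms of
quaternionic forms. Section~\ref{sec:shimura} collects what we need about
Shimura curves, and Section~\ref{sec:resolution} carries out the main step.
Section~\ref{sec:criterion} gives a criterion for passing from group homology
to spectra. The results stated above are proved in Section~\ref{sec:proofs}.

\section{Supersingular curves and trees}\label{sec:trees}

Until the end of Section~\ref{sec:resolution} the set $S$ is finite.
Pontryagin duality is denoted by $(-)^\vee$.

Let $\mathbf G$ be the algebraic group $D^\times/\GG_m$ and let
$G=\mathbf G(\QQ_p)$. Let $P$ and $P^1$ be the images of $\MS_2$ and $\MSL_2$
in $G$, and let $P^0\subset P^1$ be the normal $p$-Sylow subgroup of $G$. The
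norm identifies $G/P^1$ with $\QQ_p^\times/(\QQ_p^\times)^2$, and
$P^1=\MSL_2/\{\pm1\}$ has index $2$ in $P$.

These groups have no $p$-torsion, because no quadratic extension of $\QQ_p$
contains a primitive $p$th root of unity. They therefore satisfy Poincar\'e
duality in dimension $3$ \cite{Lazard}. The adjoint representation has
determinant $1$, so $G$ acts trivially on their top cohomology. The Frattini
quotient of $P^0$ is $\FF_{p^2}$ \cite[\S2]{BL}, on which a Teichm\"uller unit
$\zeta$ of norm $1$ acts by $\zeta^2$. Hence $H^1_c(P^1;\FF_p)=0$, and
\begin{equation}\label{eq:S3}
H^*_c(G;\FF_p)=H^*_c(P^1;\FF_p)=H^*_c(\MSL_2;\FF_p)\cong H^*(S^3;\FF_p).
\end{equation}
The ring $\Lambda=\FF_p[[P^0]]$ is local and Noetherian, and duality gives
\begin{equation}\label{eq:ext}
\Ext^i_\Lambda(F,\Lambda)=0\quad\text{for $F$ finite and $i\le2$.}
\end{equation}

For a prime $r\ne p$, let $K_r\subset\mathbf G(\QQ_r)\cong PGL_2(\QQ_r)$ be the
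image of $(\cO\otimes\ZZ_r)^\times$. It is the stabilizer of a vertex of the
Bruhat--Tits tree $\mathcal T_r$. For $q\in S$, let $K_q'$ be the stabilizer of
an adjacent vertex and let $I_q=K_q\cap K_q'$. Put
$$
K^p=\prod_{q\in S}I_q\prod_{r\notin S\cup\{p\}}K_r,\qquad
Y=\mathbf G(\QQ)\backslash\mathbf G(\Af)/K^p,\qquad \cA=\Fun(Y).
$$
The group $P^0$ acts freely on $Y$ with finitely many orbits, so $\cA$ is an
injective discrete $\FF_p[P]$-module. By Deuring's correspondence, $Y/P$ is the
set of supersingular curves with a cyclic subgroup of order $\prod_{q\in S}q$.

The polynomial ring $\TT=\FF_p[T_r:r\notin S\cup\{p\}]$ acts on $\cA$ by Hecke
operators. For $q\in S$ the number $q+1$ is prime to $p$, so averaging over
$K_q/I_q$ and $K_q'/I_q$ defines idempotent operators $e_q$ and $e_q'$. Put
$f_q=1-e_q'$. Operators at different primes commute with each other and with
$P$. For any module $W$ on which $e_q$ and $f_q$ act, define complexes in
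degrees $0$ and $1$ by
$$
U_qW=\bigl[e_qW\xrightarrow{f_q}f_qW\bigr],\qquad
L_qW=\bigl[f_qW\xrightarrow{e_q}e_qW\bigr].
$$
Both are exact functors of $W$, and we apply them to complexes by taking total
complexes. For $T\subseteq S$, let $U_T$, $L_T$ and $e_T$ be the composites
over $q\in T$, and let $\Gamma^1_T$ be the norm $1$ group of $\cO[1/T]$.

\begin{lem}\label{lem:cochains}
For nonempty $T\subseteq S$, the complex $U_Te_{S\setminus T}\cA$ computes
$H^*(\Gamma^1_T;\Fun(P))$, and its $P$-invariants compute
$H^*(\Gamma_T^1;\FF_p)$. Restriction from $\Gamma^1$ to $\Gamma^1_T$ is induced
by the projections $U_qW\to e_qW$ for $q\notin T$.
\end{lem}

\begin{proof}
Let $J$ be the image of
$\prod_{q\in T}SL_2(\QQ_q)\cdot(\cO\otimes\widehat\ZZ)^\times$ in
$\mathbf G(\Af)$. Strong approximation gives $\mathbf G(\Af)=\mathbf G(\QQ)J$.
An element of $\mathbf G(\QQ)\cap J$ has positive norm of even valuation at
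every prime, so $\mathbf G(\QQ)\cap J=\Gamma^1_T/\{\pm1\}$. Consider the
$\Gamma^1_T$-equivariant cellular cochains of $\prod_{q\in T}\mathcal T_q$ with
values in $\Fun(P)$. It follows that they are obtained from
$e_{S\setminus T}\cA$ by applying, for each $q\in T$, the functor
\begin{equation}\label{eq:graph}
W\longmapsto\bigl[e_qW\oplus e_q'W\to W\bigr],\qquad(x,y)\mapsto x-y.
\end{equation}
These cochains compute group cohomology, since the cell stabilizers are finite
of order prime to $p$. The same holds with coefficients $\Fun(P)^P=\FF_p$.
Dividing \eqref{eq:graph} by its acyclic subcomplex $e_q'W\to e_q'W$ gives
$U_qW$.
\end{proof}

Let $\cN\subset\cA$ consist of the functions which factor through the norm.
The norm takes values in
$$
\QQ_{>0}\backslash\Af^\times/(\Af^\times)^2\prod_{r\ne p}\ZZ_r^\times
\cong\ZZ_p^\times/(\ZZ_p^\times)^2,
$$
so $\cN\cong\Fun(P/P^1)$. On $\cN$ we have $e_q=1$ and $f_q=0$, and hence
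\begin{equation}\label{eq:N}
U_q\cN=\cN,\qquad L_q\cN=\cN[-1].
\end{equation}
The \emph{new quotient} and the \emph{new subspace} at $q$ are
$$ Z_q=H^1(U_q\cA),\qquad Z_q'=H^0(L_q\cA). $$

\begin{lem}\label{lem:purity}
Let $q\in S$.
\begin{enumerate}
\item We have $H^0(U_q\cA)=\cN$ and $H^1(L_q\cA)=0$.
\item Let $c$ be a map of $P^0$-modules from a direct summand of $Z_q$ to a
direct summand of $Z_q'$. If $c$ has finite kernel and cokernel, then it is an
isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
A function in $H^0(U_q\cA)$ is invariant under $K_q$ and $K_q'$, hence under
$SL_2(\QQ_q)$. By strong approximation it lies in $\cN$.

The module $M=\cA^\vee=\FF_p[[Y]]$ is free of finite rank over $\Lambda$. For
$V$ open and normal in $P^0$, the operators $e_q$, $f_q$ and $T_r$ are
self-adjoint for the pairing $\sum_y\varphi(y)\varphi'(y)$ on $\Fun(Y/V)$. In
the limit we obtain an isomorphism
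\begin{equation}\label{eq:selfdual}
M\cong M^*=\Hom_\Lambda(M,\Lambda)
\end{equation}
under which each of these operators corresponds to its transpose. Here left and
right modules are identified by $g\mapsto g^{-1}$.

Choose a resolution by free modules of finite rank
$$ M_3\to M_2\to f_qM\xrightarrow{e_q}e_qM\to\cN^\vee\to0. $$
By \eqref{eq:ext} and \eqref{eq:selfdual}, the transposed sequence
$$ 0\to e_qM\xrightarrow{f_q}f_qM\to M_2^*\to M_3^* $$
is exact. Its first map is Pontryagin dual to the differential of $L_q\cA$,
which proves (1). We also see that
$$
Z_q^\vee=\ker(f_qM\to e_qM),\qquad (Z_q')^\vee\cong\ker(M_2^*\to M_3^*).
$$
If $A$ is a direct summand of the kernel of a map between free modules of
finite rank, then \eqref{eq:ext} gives $\Hom(F,A)=\Ext^1(F,A)=0$ for finite
$F$. This applies to the source and target of $c^\vee$. Thus $c^\vee$ is
injective. Its cokernel splits off from the target, and is therefore zero.
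\end{proof}

The space $\cA$ is the direct sum of its localizations $\cA_\fm$ at finitely
many maximal ideals of $\TT$. Call $\fm$ \emph{relevant} if $U_\ell\cA_\fm$ is
not acyclic, and let $\cB$ be the sum of the $\cA_\fm$ for relevant $\fm$. Then
$\cN\subset\cB$. When $\ell\in T$, we may replace $\cA$ by $\cB$ in
Lemma~\ref{lem:cochains}.

Let $\cG$ be the Galois group of the maximal extension of $\QQ$ unramified
outside $S\cup\{p,\infty\}$. Let $\Fr_r$ denote a geometric Frobenius element,
and let $\nu$ be the inverse of the mod $p$ cyclotomic character, so that
$\nu(\Fr_r)=r$. For $\chi\in\{1,\nu^{(p-1)/2}\}$, let $\fm_\chi$ be the
Eisenstein ideal generated by the elements $T_r-\chi(\Fr_r)(1+r)$.

\begin{lem}\label{lem:eis}
Let $\fm$ be relevant, and let $\psi:\cG\to(\TT/\fm)^\times$ be a continuous
character with $T_r\equiv\psi(\Fr_r)+r\psi(\Fr_r)^{-1}$ for all
$r\notin S\cup\{p\}$. Then $\psi=\chi$ or $\psi=\chi\nu$ for one of the two
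characters $\chi$, and $\fm=\fm_\chi$.
\end{lem}

\begin{proof}
The operator $z=(e_\ell-e_\ell')^2$ is central in the Iwahori--Hecke algebra of
$PGL_2(\QQ_\ell)$. It acts on $e_\ell\cA$ as $e_\ell f_\ell$ and on
$f_\ell\cA$ as $f_\ell e_\ell$, so it is not invertible on $\cA_\fm$. Since
$\cA_\fm$ is a union of finite $z$-stable subspaces, $z$ has nonzero kernel,
and this kernel contains a nonzero $P^0$-invariant vector. Apply the
Deligne--Serre lifting lemma to the $\ZZ_p$-valued functions on $Y/P^0$. We
obtain an automorphic representation $\pi$ of $\mathbf G$, with nonzero
$K^p$-invariants, whose Hecke eigenvalues lift $\fm$ and on which $z$ acts by a
non-unit.

Let $\rho_\pi$ be the associated two-dimensional representation of $\cG$,
normalized so that $\Fr_r$ has trace $T_r$ and determinant $r$. If $\pi_\ell$
is spherical with Hecke eigenvalue $a$, then $z$ acts by $1-a^2/(\ell+1)^2$.
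Otherwise $\pi_\ell$ is an unramified twist of the Steinberg representation. By
local-global compatibility \cite{Carayol}, in both cases the eigenvalues of
$\rho_\pi(\Fr_\ell)$ reduce to $\{1,\ell\}$ or $\{-1,-\ell\}$, and inertia at
every prime of $S$ acts unipotently. The character $\psi$ is a constituent of
the reduction of $\rho_\pi$. It is therefore unramified outside $p$, so it is a
power of $\nu$. Such a character is determined by its value on $\Fr_\ell$,
because $\ell$ is a primitive root.
\end{proof}

\section{Two uniformizations of a Shimura curve}\label{sec:shimura}

Fix $q\in S$. Let $B$ be the indefinite quaternion algebra of discriminant
$pq$, and let $D'$ be the definite one of discriminant $q$. Identify $B$ with
$D$ at the finite primes other than $q$, and $D'$ with $B$ at the finite primes
other than $p$. Form $K_B^p$ from $K^p$ by replacing $I_q$ with the image of
the units of the maximal order of $B_q$. For $V\subset P^0$ open and normal in
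$P$, let $X_V$ be the Shimura curve over $\QQ$ for $B^\times/\GG_m$ of level
$VK_B^p$, and put
$$
\cH^i=\varinjlim_VH^i_{\text{\'et}}(X_V\otimes\overline\QQ;\FF_p).
$$
These groups carry commuting actions of $\cG$, $P$, $\TT$ and the Hecke
operators at the primes of $S\setminus\{q\}$. Each $X_V$ has at most two
geometric components, so $\cH^0$ and $\cH^2$ are finite. On $\cH^1$ we have the
Eichler--Shimura relation
\begin{equation}\label{eq:ES}
\Fr_r+r\Fr_r^{-1}=T_r\qquad(r\notin S\cup\{p\}).
\end{equation}
Let $\phi\in\cG$ be the image of a lift of the geometric Frobenius of the
unramified quadratic extension $\QQ_{q^2}$ of $\QQ_q$. Thus
$\nu(\phi)=q^2\ne1$.

\begin{prop}\label{prop:CD}
The space $\cH^1$ is the direct sum of the eigenspaces $\phi=1$ and $\phi=q^2$.
They are isomorphic to $Z_q$ and $Z_q'$ respectively, compatibly with $P$,
$\TT$ and the operators $e_{q'}$, $f_{q'}$ for $q'\ne q$.
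\end{prop}

\begin{proof}
The \v Cerednik--Drinfeld theorem \cite{BoutotCarayol} identifies $X_V$ over
$\QQ_{q^2}$ with the union of split Mumford curves
$$
\mathbf G(\QQ)\backslash\bigl(\mathfrak H_q\times\ZZ/2\times
\mathbf G(\Af^q)/VK^{p,q}\bigr),
$$
compatibly with Hecke correspondences away from $q$. Here $\mathfrak H_q$ is
the $q$-adic upper half plane, $K^{p,q}$ is the part of $K^p$ away from $q$,
and $\mathbf G(\QQ)$ acts on $\ZZ/2$ through the $q$-adic valuation of the
norm. The dual graph of the special fiber is obtained by replacing
$\mathfrak H_q$ with $\mathcal T_q$. Its cochain complex is \eqref{eq:graph}
with $W=\cA^V$, and its space of harmonic cochains is $\ker e_q\cap\ker e_q'$.
The vanishing cycle sequence of this semistable curve is therefore
$$
0\to H^1(U_q\cA^V)\to H^1_{\text{\'et}}(X_V\otimes\overline\QQ;\FF_p)\to
H^0(L_q\cA^V)(-1)\to0.
$$
The element $\phi$ acts on the outer terms by the distinct scalars $1$ and
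$q^2$. Now take the colimit over $V$.
\end{proof}

We turn to the uniformization at $p$. Let $\fm=\fm_\chi$ be Eisenstein. Let
$Y'$ be the analog of $Y$ for $D'$ and the level $K_B^p$, and put
$$ \Pi=\Fun(Y')_\fm. $$
This is an admissible representation of $PGL_2(\QQ_p)$. Let $\widehat\TT$ be
the closed $\ZZ_p$-algebra of endomorphisms of $\ZZ_p[[Y']]_\fm$ generated by
the $T_r$. It carries a two-dimensional pseudocharacter of $\cG$ with
$\Fr_r\mapsto T_r$. It is thus a quotient of a pseudodeformation ring, and so
is Noetherian \cite{Chenevier}. We use four known results.

\begin{enumerate}
\item[(a)] (Pa\v sk\=unas \cite{PasImage}; this uses $p\ge5$.) The category of
locally admissible smooth representations of $PGL_2(\QQ_p)$ on torsion
$\ZZ_p$-modules is a product of blocks. The irreducible objects in the block of
$\chi\circ\det$ are this character, its twist of the Steinberg representation,
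and one principal series representation. The center $\mathcal Z$ of the block
is the ring of pseudodeformations, with fixed determinant, of the restriction
of $\chi\oplus\chi\nu$ to $\Gal(\overline\QQ_p/\QQ_p)$. The block is
anti-equivalent to the category of compact modules over an algebra which is
finite over $\mathcal Z$.

\item[(b)] (Pan \cite[\S3.5]{Pan}, Pa\v sk\=unas--Tung \cite[\S7]{PT}.) The
representation $\ZZ_p[[Y']]_\fm^\vee$ lies in this block, and $\mathcal Z$ acts
on it through the local homomorphism $\mathcal Z\to\widehat\TT$ given by
restricting the pseudocharacter.

\item[(c)] (Scholze \cite[\S\S3, 6]{Scholze}.) There is an exact functor
$\tau\mapsto\mathcal F_\tau$ from admissible $\FF_p$-representations of
$GL_2(\QQ_p)$ to \'etale sheaves on the adic space $\mathbb P^1_{\mathbb C_p}$.
It takes characters to local systems of rank $1$. The groups
$\cS^i(\tau)=H^i(\mathbb P^1_{\mathbb C_p};\mathcal F_\tau)$ vanish for $i>2$,
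and $\cS^i(\Fun(Y'))\cong\cH^i$ as $\TT$-modules.

\item[(d)] (Ludwig \cite{Ludwig}.) If $\tau$ is induced from a character of the
Borel subgroup, then $\cS^2(\tau)=0$.
\end{enumerate}

Two of these are stated in the references in slightly different settings. Pan
proves (b) for an algebra unramified at all finite places, and \cite{PT}
axiomatizes his argument. It does not involve the algebra away from $p$. The
$PGL_2(\ZZ_p)$-algebraic vectors are dense in the continuous functions
$Y'\to\QQ_p$ and are spanned by classical eigenforms, and on the representation
generated by such a form the two actions of $\mathcal Z$ agree by
\cite{BergerBreuil,BreuilEmerton}. Scholze states the last isomorphism in (c)
for $B^\times$ and with coefficients $\QQ_p/\ZZ_p$. His proof exhibits the
curve of infinite level as the bundle over $\mathbb P^1$, associated to the
Lubin--Tate tower, whose fiber is the double coset space of $D'$. This
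description passes to the quotient by the center and applies equally to the
coefficients $\FF_p$.

For a sequence $\mathbf t=(t_1,\dots,t_m)$ in $\TT$, write $K(\mathbf t;-)$ for
the Koszul chain complex and $H_j(\mathbf t;-)$ for its homology.

\begin{prop}\label{prop:koszul}
Let $\fm=\fm_\chi$ and $n\ge1$. There is a finite sequence $\mathbf t$ in
$\fm^n$ such that $H_0(\mathbf t;\cH^1_\fm)$ and $H_1(\mathbf t;\cH^1_\fm)$ are
finite.
\end{prop}

\begin{proof}
Since $\widehat\TT$ is Noetherian, we may choose $\mathbf t$ in $\fm^n$ to
generate an open ideal of $\widehat\TT/p$. The Koszul homology and cohomology
groups of $\Pi$ are admissible and are killed by $\mathbf t$. By (b) they lie
in the block of (a) and are killed by an open ideal of $\mathcal Z$. An
admissible representation has a socle of finite length, so the corresponding
compact module is finitely generated. By (a), all of these groups therefore
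have finite length.

Let $V$ be the kernel of $PGL_2(\ZZ_p)\to PGL_2(\FF_p)$, and put
$\Lambda'=\FF_p[[V]]$. For every $\tau$ of finite length in the block,
\begin{equation}\label{eq:grade}
\Ext^i_{\Lambda'}(\tau^\vee,\Lambda')=0\quad\text{for }i\le1.
\end{equation}
Indeed, for a character these groups are concentrated in degree $3$. For a
representation induced from the Borel subgroup, $\tau^\vee$ is a finite sum of
modules induced from the trivial module of a two-dimensional subgroup of $V$,
so they are concentrated in degree $2$. The Steinberg representation and the
general case follow from long exact sequences.

The module $M'=\Pi^\vee$ is free of finite rank over $\Lambda'$, and the
homology groups of $K(\mathbf t;M')$ satisfy \eqref{eq:grade}. By the universal
coefficient spectral sequence, $\Hom_{\Lambda'}(K(\mathbf t;M'),\Lambda')$ has
no cohomology in degrees $0$ and $1$. The self-duality \eqref{eq:selfdual}
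holds for $M'$ as well, and identifies this complex with
$K(\mathbf t;\Pi)^\vee$. Thus
$$ H_0(\mathbf t;\Pi)=H_1(\mathbf t;\Pi)=0. $$

Apply $\mathcal F$ to $K(\mathbf t;\Pi)$, and let $\mathbb H^*$ be the
hypercohomology of the result. There are two spectral sequences
$$
\cS^i(H_j(\mathbf t;\Pi))\Rightarrow\mathbb H^{i-j},\qquad
H_j(\mathbf t;\cH^i_\fm)\Rightarrow\mathbb H^{i-j}.
$$
The first gives $\mathbb H^1=0$ and $\mathbb H^0=\cS^2(H_2(\mathbf t;\Pi))$.
The functor $\cS^2$ is right exact, so (c) and (d) show that it takes finite
values on the three irreducible objects of the block. Hence $\mathbb H^0$ is
finite. In the second spectral sequence all terms with $i\ne1$ are finite, and
the proposition follows.
\end{proof}

\section{A Hecke-equivariant resolution}\label{sec:resolution}

We begin with a computation in Galois cohomology. The use of Herbrand's theorem
at the Eisenstein ideal goes back to Mazur \cite{Mazur}.

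\begin{lem}\label{lem:herbrand}
The group $H^1_c(\cG;\nu)$ has dimension at most $1$.
\end{lem}

\begin{proof}
The restriction of a class to inertia at $q\in S$ is a Frobenius-invariant
element of $\Hom(\ZZ_p(1),\FF_p(-1))$, which is zero because $q^2\not\equiv1$.
Every class is therefore unramified outside $p$. A class which also vanishes at
$p$ is determined by an equivariant homomorphism from the class group of
$\QQ(\mu_p)$ to $\nu$. By Herbrand's theorem \cite[Thm.~6.17]{Washington}, a
nonzero such homomorphism would force $p$ to divide the numerator of $B_2=1/6$.
So $H^1_c(\cG;\nu)$ embeds in $H^1(\QQ_p;\nu)$. Since $\nu$ and $\nu^2$ are
nontrivial at $p$, local duality and the Euler characteristic formula show that
the latter group has dimension $1$.
\end{proof}

The following resolution has the self-dual shape predicted in \cite{Bmod}. The
essential point for us is its compatibility with the other primes of $S$.

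\begin{thm}\label{thm:resolution}
For each $q\in S$ there is an exact sequence
$$
0\to\cN\to e_q\cB\xrightarrow{f_q}f_q\cB\xrightarrow{c_q}f_q\cB
\xrightarrow{e_q}e_q\cB\to0
$$
in which $c_q$ commutes with $P$ and with $e_{q'}$, $f_{q'}$ for all
$q'\in S\setminus\{q\}$.
\end{thm}

\begin{proof}
Fix a relevant ideal $\fm$, and use Proposition~\ref{prop:CD} to write
$$ \cH=\cH^1_\fm=Z\oplus Z',\qquad Z=(Z_q)_\fm,\quad Z'=(Z_q')_\fm. $$
We may assume $\cH\ne0$. For $x\in\FF_p[\cG]$, let $b(x):Z'\to Z$ and
$c(x):Z\to Z'$ be the off-diagonal entries of $x$. They commute with $P$,
$\TT$, $e_{q'}$ and $f_{q'}$. By Lemma~\ref{lem:purity}(1), it suffices to find
$h\in\cG$ for which $c(h)$ is an isomorphism. The formal part of the argument
follows the theory of generalized matrix algebras \cite[Ch.~1]{BC}.

Let $A$ be the closure of the image of $\TT$ in $\End(\cH)$. It is a profinite
local ring, since $\cH$ is a union of finite submodules stable under $\TT$ and
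$\cG$. Define an anti-involution of $\FF_p[\cG]$ by $g^*=\nu(g)g^{-1}$, and let
$t(x)$ be the endomorphism $x+x^*$ of $\cH$. By \eqref{eq:ES} and the
Chebotarev density theorem, $t$ takes values in $A$, and these values
topologically generate $A$. In particular $t(x)$ is diagonal, so
$$ b(x^*)=-b(x),\qquad c(x^*)=-c(x). $$
The element $\epsilon=(\phi-q^2)/(1-q^2)$ acts as the projection onto $Z$, and
$\epsilon^*$ acts as the projection onto $Z'$. Put
$$
a(x)=t(\epsilon x\epsilon)=\epsilon x\epsilon+\epsilon^*x^*\epsilon^*\in A,
\qquad d(x)=a(x^*)\in A.
$$
The diagonal entries of $x$ are then $a(x)|_Z$ and $d(x)|_{Z'}$. We have
$t=a+d$ and $a(1)=a(\phi)=1$. Multiplying matrices, we find for $g,h\in\cG$
that
\begin{align}
c(gh)&=a(h)c(g)+d(g)c(h),\label{eq:cocycle}\\
a(gh)-a(g)a(h)&=b(g)c(h)\oplus c(h)b(g).\label{eq:pairing}
\end{align}
Denote the element \eqref{eq:pairing} of $A$ by $\langle g,h\rangle$. If some
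$\langle g,h\rangle$ is a unit, then $c(h)$ is an isomorphism. We may therefore
assume that the closed ideal $J$ generated by these elements is proper.

\medskip\noindent\emph{Claim 1:}
We have $\fm=\fm_\chi$, where $a$ and $d$ reduce to $\chi$ and $\chi\nu$, and
the ring $A/J$ is finite.

\medskip\noindent\emph{Proof of Claim 1:}
Modulo $J$, the function $a$ is a continuous character of $\cG$, and
$d=\nu a^{-1}$. Lemma~\ref{lem:eis} applies to its reduction. Since $a(\phi)=1$
and $\chi\nu(\phi)=q^2\ne1$, that reduction is $\chi$. The character $\chi a$
thus takes values in a pro-$p$ subgroup of $(A/J)^\times$. No prime of $S$ is
congruent to $1$ modulo $p$, so the maximal abelian pro-$p$ quotient of $\cG$
is the Galois group of the cyclotomic $\ZZ_p$-extension. In it $\phi$
topologically generates an open subgroup. Hence $a$ has finite image in
$(A/J)^\times$, and this image generates $A/J$ as an $\FF_p$-algebra.

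\medskip\noindent\emph{Claim 2:}
There is an $h_0\in\cG$ such that $c(h)\in A\,c(h_0)$ for all $h\in\cG$.

\medskip\noindent\emph{Proof of Claim 2:}
Let $\mathcal C$ be the closed $A$-submodule of $\End(\cH)$ generated by the
$c(h)$. It is profinite. Given a continuous $A$-linear map
$\lambda:\mathcal C\to\FF_p$, put $\xi(g)=\chi(g)\lambda(c(g))$. By
\eqref{eq:cocycle} and Claim~1,
$$ \xi(gh)=\xi(g)+\nu(g)\xi(h),\qquad \xi(\phi)=0. $$
A coboundary which vanishes at $\phi$ is zero, because $\nu(\phi)\ne1$. So
$\lambda\mapsto[\xi]$ is an injection into $H^1_c(\cG;\nu)$. The claim follows
from Lemma~\ref{lem:herbrand} and Nakayama's lemma.

\medskip\noindent\emph{Claim 3:}
The map $c=c(h_0)$ has finite kernel and cokernel.

\medskip\noindent\emph{Proof of Claim 3:}
By Claim~2, the elements $\langle g,h_0\rangle$ topologically generate $J$. By
\eqref{eq:pairing}, they annihilate $\ker c$ and $\coker c$. Claim~1 shows that
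both modules are killed by some power $\fm^n$. Choose $\mathbf t$ in $\fm^n$ as
in Proposition~\ref{prop:koszul}. Then $\coker c$ is a quotient of
$H_0(\mathbf t;Z')$, so it is finite. The exact sequence
$$
H_2(\mathbf t;\coker c)\to H_1(\mathbf t;\im c)\to H_1(\mathbf t;Z')
$$
shows that $H_1(\mathbf t;\im c)$ is finite. Finally, $\ker c$ equals
$H_0(\mathbf t;\ker c)$, which is finite by the exact sequence
$$ H_1(\mathbf t;\im c)\to H_0(\mathbf t;\ker c)\to H_0(\mathbf t;Z). $$

\medskip
By Claim~3 and Lemma~\ref{lem:purity}(2), the map $c$ is an isomorphism.
\end{proof}

\section{A homological criterion for a fiber sequence}\label{sec:criterion}

Let $H$ be a compact $p$-adic analytic group without $p$-torsion. Write
$\sph_p$ for the $p$-complete sphere, and define an associative ring spectrum
$$ R=\varprojlim_V\sph_p[H/V], $$
where $V$ runs over the open normal subgroups. It is connective and
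$p$-complete. Smashing with a connective spectrum of finite type commutes with
this limit, so the integral homology of $R$ is $\ZZ_p[[H]]$, concentrated in
degree $0$.

Consequently, a bounded below $R$-module whose homology is a finitely generated
projective $\ZZ_p[[H]]$-module in degree $0$ is a retract of a finite free
module, and is determined by its homology. The trivial module $\ZZ_p$ has a
finite resolution by finitely generated projectives \cite{Lazard}. By induction
on its length, this lifts to a finite filtration of the $R$-module $\sph_p$.
Thus $\sph_p$ is a compact $R$-module, and for every $R$-module $W$ there is a
spectral sequence
\begin{equation}\label{eq:UCSS}
\Ext^*_{\ZZ_p[[H]]}(\ZZ_p,\pi_*W)\Rightarrow\pi_*F_R(\sph_p,W).
\end{equation}

For an abstract subgroup $\Delta\subset H$, let $X$ be the $p$-completion of
the homotopy orbit spectrum $R_{h\Delta}$ for the right action. It is a left
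$R$-module with an augmentation $X\to\sph_p$. For $p$-complete $W$ we have
$$
H_*(X;\FF_p)=H_*(\Delta;\FF_p[[H]]),\qquad F_R(X,W)=W^{h\Delta}.
$$

\begin{prop}\label{prop:criterion}
Suppose that
\begin{enumerate}
\item $H^*_c(H;\FF_p)\cong H^*(S^3;\FF_p)$;
\item $H_i(\Delta;\FF_p)=0$ for $i>0$;
\item for $i\ge0$, the $H$-module $H_i(\Delta;\FF_p[[H]])$ is the trivial
module $\FF_p$ if $i$ is even, and zero if $i$ is odd.
\end{enumerate}
Then there is a cofiber sequence of $R$-modules $\Sigma^2X\to X\to\sph_p$.
\end{prop}

\begin{proof}
Let $X'$ be the fiber of the augmentation. It is $p$-complete and bounded
below, with mod $p$ homology $\FF_p$ in degrees $2,4,\dots$. It is therefore
$1$-connected, and it is the totalization of its Adams resolution
$H\FF_p^{\wedge(\bullet+1)}\wedge X'$. The homotopy groups of each term are
$\FF_p$-vector spaces with trivial $\Delta$-action. By (2), the map
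$(X')^{h\Delta}\to X'$ is an equivalence. A class in $\pi_2X'$ which generates
$H_2(X';\FF_p)$ thus determines a map of $R$-modules
$$ \theta:\Sigma^2X\to X', $$
and $\theta$ is an isomorphism on $H_2(-;\FF_p)$.

Consider the functor $\Phi=H\FF_p\wedge_R(-)$. By (2), $\pi_*\Phi X$ is $\FF_p$
in degree $0$. By (1), $\pi_*\Phi\sph_p$ is $\FF_p$ in degrees $0$ and $3$.
Hence $\pi_*\Phi X'$ is concentrated in degree $2$, where it equals
$H_2(X';\FF_p)$. So $\Phi\theta$ is an equivalence. The mod $p$ homology groups
of the cofiber of $\theta$ are finite, with trivial composition factors. If
they were not all zero, the coinvariants of the lowest nonzero one would give a
nonzero homotopy group of the cofiber of $\Phi\theta$. Therefore $\theta$ is an
isomorphism on mod $p$ homology, and hence an equivalence.
\end{proof}

Now take $H=G$. The Frobenius endomorphism $\varpi\in\cO$ satisfies
$\varpi^2=-p$, and $\Gal$ acts on $\cO$ through conjugation by $\varpi$.
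Sending the generator of $\Gal$ to $\varpi$ identifies $\GG_2/\ZZ_p^\times$
with $G$. For $V$ open and normal in $G$, let $E_V$ be the Devinatz--Hopkins
homotopy fixed point spectrum of its preimage in $\GG_2$. It is a module over
$\sph_p[G/V]$, so
$$ E'=L_{K(2)}\varinjlim_VE_V=E^{h\ZZ_p^\times} $$
is a module over $R$.

\begin{lem}\label{lem:DH}
The natural maps $\sph_{K(2)}=E_G\to F_R(\sph_p,E')$ and
$E'\to E^{h(\pm\ell^\ZZ)}$ are equivalences.
\end{lem}

\begin{proof}
All four spectra are $K(2)$-local, so it suffices to smash with
$\kappa=E/(p,u_1)$. By \cite[Thm.~2]{DH}, the groups $\kappa_*E'$ and
$\kappa_*E$ consist of the locally constant $\kappa_*$-valued functions on $G$
and on $\GG_2$. Compactness gives
$\kappa\wedge F_R(\sph_p,E')\simeq F_R(\sph_p,\kappa\wedge E')$, and for
$W=\kappa\wedge E'$ the spectral sequence \eqref{eq:UCSS} collapses to
$\kappa_*$. This proves the first assertion. Homotopy fixed points for
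$\{\pm1\}\times\ell^\ZZ$ also commute with smashing, as $p$ is odd. Since
$\ell$ topologically generates $\ZZ_p^\times$, translation by $\ell$ minus the
identity is surjective on $\Fun(\GG_2)$, with kernel $\Fun(G)$. This proves the
second.
\end{proof}

\section{Proof of Theorems~\ref{thm:sphere} and~\ref{thm:main} and of
Corollaries~\ref{cor:wang} and~\ref{cor:two}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main} for finite $S$]
Write $S=\{q_1,\dots,q_s\}$ with $q_1=\ell$. By Theorem~\ref{thm:resolution},
the map $c_q$ defines a chain map $U_q\cB\to L_q\cB[-1]$ whose fiber is
quasi-isomorphic to $\cN$, compatibly with the idempotents at the other primes.
For $0\le k\le s$ put
$$ C_k=L_{q_1}\cdots L_{q_k}U_{q_{k+1}}\cdots U_{q_s}\cB\,[-k]. $$
This complex is concentrated in degrees at least $k$. Using $c_{q_{k+1}}$ and
\eqref{eq:N}, we obtain $P$-equivariant exact triangles
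\begin{equation}\label{eq:triangle}
\cN[-2k]\to C_k\to C_{k+1}\qquad(0\le k<s).
\end{equation}
The fiber of $C_0\to C_s$ therefore has cohomology $\cN$ in degrees
$0,2,\dots,2s-2$, and zero in all other degrees. Below degree $s$ this is also
the cohomology of $C_0$, which is $H^*(\Gamma^1;\Fun(P))$ by
Lemma~\ref{lem:cochains}.

The $P$-module $H^*(\Gamma^1;\Fun(P))$ is induced from the $P^1$-module
$H^*(\Gamma^1;\Fun(P^1))$. The latter equals $H^*(\Gamma^1;\Fun(\MSL_2))$,
because the central element $-1$ lies in $\Gamma^1$ and $p$ is odd. Since $\cN$
is two-dimensional with trivial $P^1$-action, this proves (1).

For (2), note that Theorem~\ref{thm:resolution} is an injective resolution of
the $P$-module $\cN$. Its $P$-invariants compute
$H^*_c(P;\cN)=H^*_c(P^1;\FF_p)$. By \eqref{eq:S3} we obtain
$$
H^0(U_q\cB^P)=\FF_p,\qquad
c_q:H^1(U_q\cB^P)\xrightarrow{\ \cong\ }H^0(L_q\cB^P),\qquad
H^1(L_q\cB^P)=\FF_p.
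$$
The functional $\mu(\varphi)=\sum_{y\in Y/P}\varphi(y)/|\Aut(y)|$ on $\cB^P$ is
unchanged by composition with any $e_q$ or $e_q'$. The Eichler--Deuring mass
formula gives
$$ \mu(1)=\frac{p-1}{24}\prod_{q\in S}(q+1)\ne0\quad\text{in }\FF_p. $$
Thus $\cB^P=\FF_p\oplus\cB_0$, where $\cB_0=\ker\mu$ is stable under all the
idempotents. The constants account for $H^0(U_q\cB^P)$ and $H^1(L_q\cB^P)$.
Hence $U_q\cB_0$ has cohomology only in degree $1$, and $L_q\cB_0$ only in
degree $0$, and $c_q$ identifies these two groups. It follows that
$U_q\cB_0\simeq L_q\cB_0[-1]$, compatibly with the other idempotents. Applying
this at each prime gives $U_S\cB_0\simeq L_S\cB_0[-s]$, which has no cohomology
below degree $s$. Since $U_S\FF_p=\FF_p$, Lemma~\ref{lem:cochains} yields (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for infinite $S$]
Return for a moment to the preceding proof, and let $T=\{q_1,\dots,q_k\}$. The
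maps $c_{q_1},\dots,c_{q_k}$ commute with the projections $U_qW\to e_qW$ for
$q\notin T$. We thus obtain a map from the first $k$ triangles
\eqref{eq:triangle} to triangles of the same form built from
$e_{S\setminus T}\cB$, and it is the identity on the terms $\cN[-2j]$. By
Lemma~\ref{lem:cochains}, restriction
\begin{equation}\label{eq:stable}
H^i(\Gamma_S^1;\Fun(\MSL_2))\to H^i(\Gamma^1_T;\Fun(\MSL_2))
\end{equation}
is an isomorphism for $i<|T|$.

When $S$ is infinite, $\Gamma^1$ is the union of the groups $\Gamma^1_T$ over
an increasing sequence of finite sets $T\ni\ell$. In each degree, and for both
coefficient modules, the resulting tower of cohomology groups is eventually
constant. The theorem follows from the Milnor exact sequence.
\end{proof}

For finite $T$, the cellular complexes in the proof of
Lemma~\ref{lem:cochains} show that $H_i(\Gamma^1_T;\FF_p[[\MSL_2]])$ is
Pontryagin dual to $H^i(\Gamma^1_T;\Fun(\MSL_2))$. Homology commutes with
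increasing unions. So for infinite $S$, Theorem~\ref{thm:main},
\eqref{eq:stable} and \eqref{eq:S3} show that $\Gamma^1\subset\MSL_2$ satisfies
the hypotheses of Proposition~\ref{prop:criterion}.

\begin{proof}[Proof of Corollary~\ref{cor:wang}]
To obtain the exact sequence, apply $F_R(-,HM)$ to the cofiber sequence of
Proposition~\ref{prop:criterion} for $\Gamma^1\subset\MSL_2$. For the second
assertion, write
$$
H^i(\Gamma^1;M)=\Ext^i_{\FF_p[[\MSL_2]]}
\bigl(C_*(\Gamma^1;\FF_p[[\MSL_2]]),M\bigr).
$$
This depends only on the truncation of the chain complex to homological degrees
at most $i$. By \eqref{eq:stable}, enlarging $S$ induces a quasi-isomorphism on
that truncation when $i<|S|$.
\end{proof}

For the last two proofs, let $\Delta$ be the image of $\Gamma\rtimes\Gal$ in
$G$. The kernel of $\Gamma\rtimes\Gal\to\Delta$ is $\pm\ell^\ZZ$. By
Lemma~\ref{lem:DH}, the functor $F_R(-,E')$ carries the augmentation
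$X\to\sph_p$ for $\Delta\subset G$ to the unit map $\sph_{K(2)}\to Q_S$.

The group $\Gamma$ contains an element of norm $\ell$ \cite[\S3]{BL}, and
$N(\varpi)=p$. Hence $\Delta$ maps onto $G/P^1\cong(\ZZ/2)^2$, and the kernel
is $\Gamma^1/\{\pm1\}$. Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
H_*(\Delta;\FF_p[[G]])\cong H_*(\Gamma^1;\FF_p[[\MSL_2]]).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
It suffices to check the hypotheses of Proposition~\ref{prop:criterion} for
$\Delta\subset G$. The first is \eqref{eq:S3}. The second holds because
$\Delta$ is an extension of a finite $2$-group by $\Gamma^1/\{\pm1\}$. By
\eqref{eq:shapiro}, the groups in the third have the required dimensions, and
$G$ acts on the one in degree $2k$ through a character $\psi_k$ of $G/P^1$.

It remains to show that each $\psi_k$ is trivial. By \eqref{eq:S3}, the group
$H^c_i(G;\psi_k)$ vanishes unless $\psi_k=1$ and $i\in\{0,3\}$. Consider the
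spectral sequence
$$
E^2_{i,j}=H^c_i(G;H_j(\Delta;\FF_p[[G]]))\Rightarrow H_{i+j}(\Delta;\FF_p).
$$
It shows that $\psi_0=1$. If $\psi_k=1$, then $E^2_{3,2k}$ is nonzero and
cannot survive. The only possible differential involving it has target
$E^2_{0,2k+2}$, so $\psi_{k+1}=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
The group $\Delta$ acts cocompactly on $\mathcal T_\ell\times\mathcal T_q$ with
finite stabilizers of order prime to $p$. So $H_*(\Delta;\ZZ_p[[G]])$ is the
homology of a complex of finitely generated projective $\ZZ_p[[G]]$-modules in
degrees $0$, $1$ and $2$. By Theorem~\ref{thm:main}, \eqref{eq:shapiro} and
Nakayama's lemma, this homology is $\ZZ_p$ in degree $0$ and zero in degree
$1$. The homology $M$ in degree $2$ is thus a third syzygy of $\ZZ_p$. Since
$G$ has cohomological dimension $3$, the module $M$ is projective.

We claim that $M\cong\ZZ_p[[Y^\sharp]]$. Both modules are projective, and
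$G/P^0$ has order prime to $p$. It therefore suffices to compare the dimensions
of $\Hom_G(-,\sigma)$ for the irreducible characteristic $0$ representations
$\sigma$ of $G/P^0$. The groups
$H^*_c(G;\sigma)=H^*(\mathfrak{sl}_2)\otimes\sigma^G$ have Euler characteristic
zero \cite{Lazard}. Hence $\dim\Hom_G(M,\sigma)$ equals the Euler
characteristic of $H^*(\Delta;\sigma)$.

We compute this as in Lemma~\ref{lem:cochains}, noting that $\Delta$ preserves
the types of the vertices of $\mathcal T_q$ but not those of
$\mathcal T_\ell$. Let $\pi$ be an automorphic representation of $\mathbf G$
which is unramified outside $p\ell q$. It contributes the multiplicity of
$\sigma^*$ in $\pi_p$ times a local Euler characteristic at each of $\ell$ and
$q$. At $\ell$ this factor is $1$ for the trivial representation, $-1$ for the
Steinberg representation, and $0$ otherwise. At $q$ the same holds with
unramified quadratic twists allowed. So the product of the two factors is
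always $0$ or $1$. The representations for which it is $1$ are in bijection
with those occurring in the smooth functions on $Y^\sharp$, with the same
component at $p$. For characters the bijection is given by the norm, and for
the others by the Jacquet--Langlands correspondence. This proves the claim.

Let $\overline F_j=F_j/\ZZ_p^\times$, a finite group of order prime to $p$. By
the claim and the remarks at the start of Section~\ref{sec:criterion}, the
fiber of $X\to\sph_p$ is $\Sigma^2\bigvee_jR_{h\overline F_j}$. Apply
$F_R(-,E')$, and use the equivalences $(E')^{h\overline F_j}\simeq E^{hF_j}$ of
\cite[Thm.~4]{DH}.
\end{proof}

\begin{rem}\label{rem:sharp}
For finite $S$, the alternating sum of the $\Lambda$-ranks of the terms of
$(U_S\cA)^\vee$ is a positive multiple of $\prod_{q\in S}(1-q)$. The completed
cohomology in degree $|S|$ is therefore infinite.

Suppose that $S$ is finite with $|S|\ge2$, and adjoin a prime
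$q\equiv1\pmod p$. The action on $\mathcal T_q$ exhibits
$\Gamma^1_{S\cup\{q\}}$ as an amalgam of two conjugates of $\Gamma^1_S$ over a
subgroup which surjects onto $\FF_q^\times$. As $H^1(\Gamma^1_S;\FF_p)=0$, the
Mayer--Vietoris sequence gives $H^2(\Gamma^1_{S\cup\{q\}};\FF_p)\ne0$. So
Theorem~\ref{thm:main} fails for $S\cup\{q\}$.
\end{rem}

\end{document}
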